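\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\vep{\varepsilon}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title{Smoothness of the free boundary for first-order\\ mean field games in arbitrary dimension}
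\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free boundary of the first-order mean field games system with a power coupling, in any dimension and for any exponent. We prove that flatness implies smoothness: if a weak solution is uniformly close to a nondegenerate smooth solution, then its free boundary is a $C^\infty$ hypersurface, and the pressure and the value function are $C^\infty$ up to it. We then show that every solution with compactly supported data is flat away from the two ends of the time horizon. Consequently, with no regularity, nondegeneracy, or connectedness assumption on the data, the support becomes a smooth, uniformly convex body after a waiting time of optimal order. The rescaled pressure, velocity, and free boundary approach the self-similar profile in every $C^k$ norm, at a rate that we determine exactly. The results cover the planning problem and the terminal cost problem.
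\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the interface between the occupied region and the vacuum in the first-order mean field games system
\be\tag{MFG}\label{mfg}
\begin{cases}
-u_t+\frac12|Du|^2=m^\theta & (x,t)\in\R^d\times(0,T),\\
m_t-\dv(mDu)=0 & (x,t)\in\R^d\times(0,T),\\
m(\cdot,0)=m_0,
\end{cases}
\ee
where $d\ge1$, $\theta>0$, and $m_0$ is a probability measure with compact support.

In the model of Lasry and Lions \cite{LL}, $m$ is the distribution of a continuum of players. Each of them pays for kinetic energy and for the local congestion $p=m^\theta$, which we call the pressure, and $u$ is the least cost available to a player. One closes the system either with a terminal cost,
\be\tag{TC}\label{tc}
u(\cdot,T)=\kappa T\,m^\theta(\cdot,T),\qquad\kappa\ge0,
\ee
or with a prescribed final distribution,
\be\tag{P}\label{pp}
m(\cdot,T)=m_T.
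\ee
The second choice is the planning problem, a form of optimal transport with congestion.

Lions \cite{Lions} discovered that, where $m>0$, the function $u$ solves a quasilinear elliptic equation in space and time. This leads to classical solutions when the density stays positive \cite{Mu1,Porretta,MM}. When it may vanish, weak solutions are obtained by convex duality \cite{Carda,CG,GMST,OPS}, and they are known to satisfy $L^\infty$ and Sobolev estimates \cite{LaSa,CPT,GMST}.

The \emph{free boundary} $\partial\{m>0\}$, where ellipticity is lost, has been analyzed for $d=1$. Cardaliaguet, Munoz, and Porretta \cite{CMP} proved that it consists of two $C^{1,1}$ curves, provided that $m_0^\theta$ is regular, is positive exactly on an interval, and vanishes linearly and concavely at the endpoints. Under hypotheses of the same kind, Munoz proved convergence to a self-similar solution \cite{Mu2}. More recently he showed that the two curves are $C^\infty$, and that $p$ and $u$ are smooth up to them if $m_0^\theta$ is smooth \cite{Mu3}. A Dirac initial mass is treated in \cite{CMP2}. These works rest on a scalar elliptic equation for the Lagrangian flow, which carries the nondegeneracy of the data forward in time and is special to one dimension. The higher-dimensional problem is raised in \cite{Mu2}, where the lack of a regularity theory is identified as the main obstacle. To our knowledge, no regularity result for the free boundary is available when $d\ge2$.

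The model for the long time behavior is the self-similar solution, found for $d=1$ in \cite{CMP}. Set
\[
\alpha=\frac2{2+d\theta},\qquad \lambda=\alpha(1-\alpha),\qquad b=2\alpha-1,\qquad
P_*(\eta)=\frac\lambda2(R_*^2-|\eta|^2),\qquad M=(P_*)_+^{1/\theta},
\]
with $R_*>0$ determined by $\int M=1$. The solution is
\be\label{self}
\cM(x,t)=t^{-d\alpha}M(x/t^\alpha),\qquad
\cU(x,t)=-\frac{\alpha|x|^2}{2t}-\frac{\lambda R_*^2}2\int_1^ts^{2\alpha-2}\,ds .
\ee
Our main result says that every solution acquires the regularity and the shape of \eqref{self}, however rough its data are. Solutions are understood in the sense of Definition \ref{def:sol}.

\begin{thm}\label{thm:main}
Let $d\ge1$, $\theta>0$, and $\Lambda\ge1$. There exists $K=K(d,\theta,\Lambda)$ with the following property. Let $(u,m)$ be a solution to \eqref{mfg}--\eqref{pp}, where $m_0$ and $m_T$ are probability measures with
\be\label{data}
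\diam(\supp m_0)\le R,\qquad \diam(\supp m_T)\le\Lambda T^\alpha,
\ee
and let $I=(KR^{1/\alpha},\,T/K)$.
\begin{enumerate}
\item In $\R^d\times I$, the pressure $m^\theta$ is locally Lipschitz and the free boundary is a $C^\infty$ hypersurface. The functions $m^\theta$ and $u$ are $C^\infty$ in $\{m>0\}$ up to the free boundary, and $Dm^\theta\ne0$ on it.
\item For every $t\in I$, the support of $m(\cdot,t)$ is a uniformly convex body, on which $m^\theta(\cdot,t)$ is uniformly concave.
\end{enumerate}
The same holds for solutions to \eqref{mfg}--\eqref{tc} with $\diam(\supp m_0)\le R$, with $K=K(d,\theta,\kappa)$.
\end{thm}

\begin{rem}
The waiting time has the optimal order. Suppose that $m_0$ has two components at a distance comparable to $R$. By Proposition \ref{prop:paths}, the support stays disconnected up to a time $cR^{1/\alpha}$. Its topology must change afterwards, and this cannot happen while part 1 holds.
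\end{rem}

\begin{rem}
Theorem \ref{thm:main} is the counterpart of the eventual regularity theorem for the porous medium equation of Kienzler, Koch, and V\'azquez \cite{KKV}, which followed the results of \cite{CVW,Koch,LeeV} for nondegenerate data. Since the data are arbitrary, the statement appears to be new even for $d=1$.
\end{rem}

The second result measures the distance to the self-similar profile. Let $\bar x(t)$ be the barycenter of $m(\cdot,t)$, which is an affine function of $t$. With $t=e^\tau$ and $x=\bar x(t)+t^\alpha\eta$, we define the rescaled pressure and velocity by
\be\label{resc}
\pi(\eta,\tau)=t^{2-2\alpha}m^\theta(x,t),\qquad
\hat v(\eta,\tau)=-t^{1-\alpha}\big(Du(x,t)+\dot{\bar x}\big)-\alpha\eta .
\ee
The relevant exponents are the positive numbers
\be\label{sigma}
\sigma_\pm=\frac{\sqrt{b^2+4\nu}\mp b}2,\qquad
\nu=\begin{cases}2\lambda& d\ge2,\\ (2+\theta)\lambda& d=1.\end{cases}
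\ee

\begin{thm}\label{thm:rate}
In Theorem \ref{thm:main}, $K$ can be chosen so that the following also holds for $t=e^\tau\in I$. The set $\Omega_\tau=\{\pi(\cdot,\tau)>0\}$ has the form $\{r\omega:\ |\omega|=1,\ 0\le r<R_*+h(\omega,\tau)\}$ with $h$ smooth, and, for every $k\ge0$,
\be\label{rate}
\sup_{\Omega_\tau}\big(|\nabla^k(\pi-P_*)|+|\nabla^k\hat v|\big)+\sup_{|\omega|=1}|\nabla^kh|
\le C_k\left(\Big(\frac{R^{1/\alpha}}t\Big)^{\sigma_-}+\Big(\frac tT\Big)^{\sigma_+}\right).
\ee
Here $\nabla$ includes the derivative in $\tau$, and $C_k$ depends only on $k,d,\theta$, and $\Lambda$ or $\kappa$. In the class \eqref{data}, neither exponent can be increased.
\end{thm}

For fixed data, letting $T\to\infty$ and then $t\to\infty$ in \eqref{rate} gives the intermediate asymptotics of \cite[Thm.~1.1]{Mu2} in every dimension.

Both theorems come from a local result, which does not involve the data at all. For a function $u$, we write
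\be\label{PN}
P[u]=-u_t+\tfrac12|Du|^2,\qquad N[u]=\partial_tP[u]-Du\cdot DP[u]-\theta P[u]\,\Delta u .
\ee
Where $m>0$, the system says that $m^\theta=P[u]$ and $N[u]=0$. We call $U\in C^\infty(\Omega)$ a \emph{reference solution} in an open set $\Omega\subset\R^{d+1}$ if $N[U]=0$ in $\Omega$ and $DP[U]\ne0$ on $\{P[U]=0\}$. Examples are $\cU$ and the uniformly accelerated front
\be\label{front}
Z(x,t)=-tx_d+\tfrac13t^3,\qquad P[Z]=x_d-\tfrac12t^2 .
\ee

\begin{thm}[Flatness implies smoothness]\label{thm:flat}
Let $U$ be a reference solution in $\Omega$, and let $\Omega'\Subset\Omega$ be open. There exist positive constants $\vep_0$ and $C_k$, $k\geq0$, with the following property. Let $u$ be a local solution in $\Omega$ with density $m$ (Definition \ref{def:local}), and assume that
\[
|u-U|\le\vep\le\vep_0\quad\text{in }\Omega .
\]
Then there exists $\tilde u\in C^\infty(\Omega')$ such that, in $\Omega'$,
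\[
m^\theta=(P[\tilde u])_+,\qquad u=\tilde u\ \text{ on }\{m>0\},\qquad DP[\tilde u]\ne0\ \text{ on }\{P[\tilde u]=0\},
\]
and $\|\tilde u-U\|_{C^k(\Omega')}\le C_k\vep$ for every $k$.
\end{thm}

We now describe the proofs. The system is the Euler--Lagrange equation of $\iint(P[u])_+^{1+1/\theta}$. As in congested traffic models \cite{BCS,CoFi}, the integrand vanishes on a convex set of gradients with nonempty interior. Thus the free boundary is a level set of a function of $\nabla u$, and $u$ is not determined in the vacuum. We turn this indeterminacy to our advantage. A solution can cross a strict barrier only where both densities vanish, so it can be cut off by the barrier without changing $m$. In an improvement of flatness scheme in the spirit of Savin \cite{Savin} and De Silva \cite{DeS}, this observation takes the place of a Harnack inequality at the free boundary. We run the scheme around approximate solutions, adding at each scale a polynomial in which $x$ has degree two and $t$ has degree one. Polynomial approximate solutions are used in a similar way, for linear equations, in \cite{DSS}. This gives derivatives of every order directly in Eulerian coordinates, with no hodograph transform. Theorem \ref{thm:flat} is proved in this manner in Section \ref{sec:flat}.

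It remains to show that solutions become flat. Section \ref{sec:est} derives scale invariant bounds for the density, the trajectories, and the value function. In Section \ref{sec:main}, we use the continuous rescaling of \cite{Mu2} and a comparison of actions to obtain convergence in energy. We then exclude stray trajectories by a blow-down argument, and prove Theorems \ref{thm:main} and \ref{thm:rate} for the planning problem. Section \ref{sec:tc} reduces the terminal cost problem to that case.

\subsection*{The initial and terminal layers}
We make no claim about the free boundary for $t\notin I$, except where Theorem \ref{thm:flat} applies, nor about higher regularity of $u$ in the vacuum. In particular, the one-dimensional results of \cite{CMP,Mu3}, which hold on all of $(0,T)$ for nondegenerate data, are not contained in ours. The structure of the singularities that form when components merge or holes close remains open.

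\section{Assumptions and preliminary results}\label{sec:prelim}

We write $X=(x,t)$. The operators $D$ and $\Delta$ act in space, and $\nabla=(D,\partial_t)$. The $C^k$ norm is the largest sup norm of a partial derivative of order at most $k$. All constants may depend on $d$ and $\theta$. We set $\beta(s)=s_+^{1/\theta}$, with the convention that $\beta'=0$ on $(-\infty,0]$.

\begin{defn}\label{def:local}
A \emph{local solution} in an open set $\Omega\subset\R^{d+1}$ is a function $u\in C(\Omega)\cap W^{1,1}_{\rm loc}(\Omega)$ with $Du\in L^2_{\rm loc}(\Omega)$, whose \emph{density} $m=\beta(P[u])$ is locally bounded and satisfies $m_t-\dv(mDu)=0$ in distributions. Two local solutions are \emph{equivalent} if they have the same density $m$ and agree a.e.\ on $\{m>0\}$.
\end{defn}

As usual in the weak theory, the Hamilton--Jacobi equation is thus an equality on $\{m>0\}$ and an inequality elsewhere. The continuity equation says that $A[u]=\beta(P[u])(-Du,1)$ is divergence free in $\R^{d+1}$. If $\Psi\in C^2$ and $\nabla P[\Psi]\neq0$ on $\{P[\Psi]=0\}$, then $A[\Psi]\in W^{1,1}_{\rm loc}$ and, since $\beta(s)=\theta s\beta'(s)$,
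\be\label{divA}
\nabla\cdot A[\Psi]=\beta'(P[\Psi])\,N[\Psi].
\ee
Expanding \eqref{PN} gives
\be\label{Nexp}
-N[\Psi]=\Psi_{tt}-2D\Psi\cdot D\Psi_t+D^2\Psi D\Psi\cdot D\Psi+\theta P[\Psi]\Delta\Psi=:a(\nabla\Psi):\nabla^2\Psi,
\ee
and the matrix $a$ is positive definite when $P[\Psi]>0$.

Local solutions and the equation $N=0$ are preserved by translations, rotations in $x$, addition of constants, the map $u\mapsto\ell^{-2}u(\ell x,t)$, and the transformations
\be\label{symm}
u^V(x,t)=u(x-Vt,t)-V\cdot x+\tfrac12|V|^2t,\qquad u_\rho(x,t)=\rho^{-3}u(\rho^2x,\rho t).
\ee
Up to the change of variables, the first map in \eqref{symm} leaves $P$ and $N$ unchanged, and the second multiplies them by $\rho^{-2}$ and $\rho^{-1}$, respectively.

\begin{lem}\label{lem:cut}
Let $u$ be a local solution in $\Omega$ with density $m$.
\begin{enumerate}
\item Let $\Psi^-\le\Psi^+$ be $C^1$ functions such that $m=0$ and $P[\Psi^\pm]\le0$ a.e.\ on $\{\pm(u-\Psi^\pm)>0\}$. Then $\max(\min(u,\Psi^+),\Psi^-)$ is a local solution equivalent to $u$.
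\item If $\Psi\in C^1$ and $|u-\Psi|\le\vep$ on $\supp m\cup\{P[\Psi]>0\}$, then there is an equivalent solution $u'$ with $|u'-\Psi|\le\vep$ in $\Omega$.
\end{enumerate}
\end{lem}
\begin{proof}
In part 1, the field $A[u]$ vanishes a.e.\ on the set where $u$ is changed, both before and after the change. Part 2 is the case $\Psi^\pm=\Psi\pm\vep$.
\end{proof}

We turn to the global problem. Let $(\cP_2,W_2)$ be the quadratic Wasserstein space over $\R^d$. We set $F(s)=s^{1+\theta}/(1+\theta)$ and $\cF(\rho)=\int F(\rho)$, with $\cF=\infty$ on measures that are not absolutely continuous. A \emph{curve} is a pair $(m,v)$, where $t\mapsto m(t)\in\cP_2$ is continuous and $m_t+\dv(mv)=0$. Its action is
\[
\cB_{s,t}(m,v)=\int_s^t\Big(\frac12\int|v|^2\,dm(r)+\cF(m(r))\Big)dr .
\]

\begin{defn}\label{def:sol}
A curve on $[0,T]$ is \emph{minimizing} if, for all $0<s<t<T$, its action $\cB_{s,t}$ is finite and minimal among curves joining $m(s)$ to $m(t)$. A \emph{solution} to \eqref{mfg}--\eqref{pp} is a local solution $u$ in $\R^d\times(0,T)$, together with its density $m$, such that $(m,-Du)$ is a minimizing curve from $m_0$ to $m_T$. For \eqref{mfg}--\eqref{tc} we require instead that $m(0)=m_0$ and that, for every $s\in(0,T)$, the quantity $\cB_{s,T}+\kappa T\cF(m(T))$ be finite and minimal among curves starting from $m(s)$.
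\end{defn}

This is the variational formulation of \cite{Carda,OPS}, localized in time so as to allow singular data. For compactly supported data in $L^{1+\theta}$, a minimizer exists by the direct method. Propositions \ref{prop:u} and \ref{prop:tc} provide the function $u$ for any minimizer with compactly supported data.

We use the superposition principle \cite[Thm.~8.2.1]{AGS}. A curve with locally finite kinetic energy is represented by a probability measure $\Q$ on paths $\gamma\in H^1_{\rm loc}((0,T);\R^d)$, under which $\gamma(t)$ has law $m(t)$ and $\dot\gamma=v(\gamma,t)$. Conversely, the marginals of a random path form a curve whose kinetic energy is at most the expected kinetic energy of the path. The next lemma shows, in particular, that Definition \ref{def:sol} includes the solutions to the planning problem studied in \cite{CMP,Mu2}. The same argument, with the terminal term included, applies to \eqref{tc}.

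\begin{lem}\label{lem:calib}
Let $u$ be a local solution in $\R^d\times(0,T)$. Assume that its density is a continuous curve in $\cP_2$ whose support is bounded locally uniformly in time, and let $\Q$ represent $(m,-Du)$. Then, for $\Q$-a.e.\ $\gamma$,
\be\label{calib}
u(\gamma(s),s)-u(\gamma(t),t)=\int_s^t\Big(\frac12|\dot\gamma|^2+m^\theta(\gamma,r)\Big)dr,\qquad0<s<t<T,
\ee
and $(m,-Du)$ is minimizing.
\end{lem}
\begin{proof}
Let $u_\vep$ and $p_\vep$ be space-time mollifications of $u$ and $p=m^\theta$. Since $m$ is locally bounded, $\partial_tu_\vep-Du\cdot Du_\vep\to-p-\frac12|Du|^2$ in $L^1(m\,dx\,dt)$, locally in time. This gives \eqref{calib}. By convexity $P[u_\vep]\le p_\vep$, so $(u_\vep,p_\vep)$ satisfies \eqref{calib} with ``$\le$'' along every $H^1$ path. Average this over the paths of a competitor $(m',v')$ of finite action and let $\vep\to0$. We obtain
\be\label{firstvar}
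\int_s^t\!\!\int\Big(\frac12|v|^2+p\Big)m\le\int_s^t\!\!\int\Big(\frac12|v'|^2+p\Big)m'
\ee
with $v=-Du$. Minimality follows from the convexity of $F$.
\end{proof}

Finally, we record two known results in the form in which they will be used. The first is Savin's small perturbation theorem \cite[Thm.~1.3]{Savin}, and the second is due to Cardaliaguet, Porretta, and Tonon \cite[Thm.~1.1]{CPT}.

\begin{thm}\label{thm:savin}
Let $\mathsf F(S,\xi,X)$ be nondecreasing in the symmetric matrix $S$, with $\mathsf F(0,0,X)=0$ for $X\in B_1$. Assume that $\mathsf F$ is uniformly elliptic and of class $C^2$ for $|S|,|\xi|\le2\delta$. There exist $c>0$ and $\gamma\in(0,1)$ such that every viscosity solution of $\mathsf F(\nabla^2z,\nabla z,X)=0$ in $B_1$ with $|z|\le c$ satisfies $\|z\|_{C^{2,\gamma}(B_{1/2})}\le\delta$. These constants depend only on the dimension, $\delta$, and the ellipticity constants and $C^2$ norm of $\mathsf F$ on that set.
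\end{thm}

\begin{thm}\label{thm:cpt}
There exists $r_0=r_0(d)>1$ with the following property. Let $f\ge0$ be bounded and continuous, and let $u$ be a bounded viscosity solution of $P[u]=f$ in $\Omega$. For $\Omega'\Subset\Omega$, the norms $\|u_t\|_{L^{r_0}(\Omega')}$ and $\|Du\|_{L^{2r_0}(\Omega')}$ are bounded in terms of $\Omega$, $\Omega'$, $\|u\|_\infty$, and $\|f\|_\infty$.
\end{thm}

\section{Regularity of flat free boundaries}\label{sec:flat}

This section contains the proof of Theorem \ref{thm:flat}. We work near the front \eqref{front}, which satisfies $Z_\rho=Z$, in the cylinders $Q_r=\{|x|<r^2,\ |t|<r\}$. Set
\[
y=x_d-\tfrac12t^2,\qquad\cT=\partial_t+t\partial_{x_d},\qquad
L=\cT^2+\theta y\Delta+\partial_{x_d},\qquad\Gamma(f,g)=\cT f\,\cT g+\theta y\,Df\cdot Dg .
\]
The derivatives of $N$ and $A$ at $Z$ are
\be\label{lin}
N'[Z]\psi=-L\psi,\qquad (A'[Z]\psi)\cdot\nabla\zeta=-\beta'(y)\,\Gamma(\psi,\zeta),
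\ee
the second formula being valid in $\{y>0\}$.

\subsection{Comparison with barriers and interior estimates}

The starting point is the Lasry--Lions identity. With $m=\beta(P[u])$ and $\bar m=\beta(P[\Psi])$,
\be\label{LLid}
-(A[u]-A[\Psi])\cdot\nabla(u-\Psi)=(m-\bar m)(P[u]-P[\Psi])+\frac{m+\bar m}2|Du-D\Psi|^2=:\cD[u,\Psi]\ge0 .
\ee

\begin{lem}[Comparison]\label{lem:comp}
Let $u$ be a local solution in $\Omega$ and let $O\Subset\Omega$ be open. Let $\Psi\in C^2(\overline O)$ satisfy $\nabla P[\Psi]\ne0$ on $\{P[\Psi]=0\}$. Fix a sign, assume that $\pm(u-\Psi)<0$ on $\partial O$, and set $E=O\cap\{\pm(u-\Psi)>0\}$. Then
\be\label{compid}
\int_E\cD[u,\Psi]=-\int_E(u-\Psi)\,\beta'(P[\Psi])\,N[\Psi].
\ee
If moreover $\pm N[\Psi]>0$ in $O\cap\{P[\Psi]>0\}$, then $P[\Psi]\le0$ in $E$ and $m=0$ a.e.\ in $E$.
\end{lem}
\begin{proof}
The function $(u-\Psi)\mathbf 1_E$ is continuous, compactly supported in $O$, and in $W^{1,1}$, with spatial gradient in $L^2$. By mollification, it may be used as a test function in $\nabla\cdot A[u]=0$ and in \eqref{divA}. Subtracting the two identities gives \eqref{compid}.

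Under the sign condition, the right-hand side of \eqref{compid} is nonpositive, and it is negative if the open set $E\cap\{P[\Psi]>0\}$ is nonempty. Hence that set is empty and $\cD[u,\Psi]=0$ a.e.\ in $E$. Since $\cD[u,\Psi]\ge m^{1+\theta}$ where $P[\Psi]\le0$, we get $m=0$ there.
\end{proof}

\begin{lem}[Interior estimates]\label{lem:int}
Let $k\ge4$, $C_0\ge1$, and let $B\subset\R^{d+1}$ be a Euclidean ball. There exist $\vep_1,C>0$, depending on $k$, $C_0$, and the radius of $B$, such that the following holds. Let $u$ be a local solution in $B$, let $\|\Pi\|_{C^{k+1}(\overline B)}\le C_0$, and assume that $|u-\Pi|\le\vep\le\vep_1$.
\begin{enumerate}
\item If $P[\Pi]\le-1/C_0$ in $B$, then $m=0$ a.e.\ in $\frac12B$.
\item If $P[\Pi]\ge1/C_0$ in $B$ and $\|N[\Pi]\|_{C^{k-1}(\overline B)}\le\vep$, then $u$ is smooth with $P[u]>0$ in $\frac12B$, and $\|u-\Pi\|_{C^k(\frac12B)}\le C\vep$.
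\end{enumerate}
\end{lem}
\begin{proof}
For part 1, fix a smooth $\psi$ equal to $-2$ in $\frac12B$ and to $2$ on $\partial(\frac34B)$. For small $\vep$ we have $P[\Pi+\vep\psi]<0$. Lemma \ref{lem:comp} applies in $\frac34B$, with $E\supset\frac12B$.

In part 2, the linearization of $N$ at $\Pi$ is uniformly elliptic and has no term of order zero. By Schauder theory and the contraction principle, there is $\hat\Pi$ with $N[\hat\Pi]=0$ in $B$, $\hat\Pi=\Pi$ on $\partial B$, and $\|\hat\Pi-\Pi\|_{C^{k,1/2}(\overline B)}\le C\vep$. Set $z=u-\hat\Pi$ and
\[
\mathsf F(S,\xi,X)=\chi(\xi)\,a(\nabla\hat\Pi(X)+\xi):(\nabla^2\hat\Pi(X)+S).
\]
Here $\chi\ge0$ is a cutoff equal to $1$ near $0$, whose support is so small that the pressure associated with the gradient $\nabla\hat\Pi+\xi$ is at least $1/(2C_0)$ on it.

We claim that $z$ is a viscosity solution of $\mathsf F=0$. Suppose that a smooth $\varphi$ touches $z$ from above at $X_0$, and that $\mathsf F(\nabla^2\varphi,\nabla\varphi,X_0)<0$. Then $\Psi=\hat\Pi+\varphi+|X-X_0|^4-\frac12r^4$ has $P[\Psi]>0$ and $N[\Psi]>0$ in $\overline B_r(X_0)$, for small $r$. Also $u<\Psi$ on $\partial B_r(X_0)$, while $u(X_0)>\Psi(X_0)$. This contradicts Lemma \ref{lem:comp}. Contact from below is treated in the same way.

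By Theorem \ref{thm:savin} and a covering argument, $z$ is small in $C^{2,\gamma}(\frac34B)$. Hence $u$ is a classical solution of the uniformly elliptic equation $N[u]=0$, and it is smooth, with uniform interior bounds. The difference $z$ then solves a homogeneous linear elliptic equation whose coefficients are locally bounded in $C^{k-2,1/2}$. The Schauder estimates give $\|z\|_{C^k(\frac12B)}\le C\|z\|_\infty\le C\vep$.
\end{proof}

\subsection{Analysis of the linearized problem}

\begin{lem}\label{lem:linear}
Let $O'\Subset O\subset\R^{d+1}$ be open, and let $O^+=O\cap\{y>0\}$. Let $\phi\in C^2(O^+)$ satisfy $|\phi|\le1$, $\beta'(y)(|\cT\phi|+y|D\phi|)\in L^1(O^+)$, and
\be\label{weaklin}
\int_{O^+}\beta'(y)\,\Gamma(\phi,\zeta)=0\qquad\text{for every }\zeta\in C_c^\infty(O).
\ee
Then $L\phi=0$, and $\|\phi\|_{C^k(O'\cap\{y>0\})}\le C(k,O,O')$ for every $k$.
\end{lem}
\begin{proof}
We use the coordinates $(x',y,t)$, where $x'=(x_1,\dots,x_{d-1})$. In these coordinates $\cT=\partial_t$ and $L=\partial_t^2+\theta y\Delta+\partial_y$. The equation $L\phi=0$ follows from \eqref{weaklin} and is elliptic for $y>0$, so it suffices to work in a box centered on $\{y=0\}$. The hypotheses are stable under mollification in the tangential variables $(x',t)$. We may therefore assume that all tangential derivatives of $\phi$ are bounded, as long as the final estimates do not depend on these bounds.

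Let $f=-\phi_{tt}-\theta y\Delta_{x'}\phi$. By \eqref{weaklin}, the identity $\partial_y(\theta y^{1/\theta}\phi_y\mathbf 1_{y>0})=y^{1/\theta-1}f\mathbf 1_{y>0}$ holds in distributions across $\{y=0\}$. Integrating it from $\{y<0\}$, we find
\be\label{normal}
\phi_y(x',y,t)=\frac1\theta\int_0^1s^{1/\theta-1}f(x',sy,t)\,ds .
\ee
By induction on the number of derivatives in $y$, this bounds every derivative of $\phi$ in terms of tangential ones. In particular, $\phi$ is smooth up to $\{y=0\}$.

We estimate the tangential derivatives by Bernstein's method. Let $g$ be $\phi_t$ or $\phi_{x_i}$ with $i<d$, so that $Lg=0$. Let $0\le\zeta\le1$ be a cutoff function in the box, and put $\omega=\zeta^3+C_1\zeta y$. From $L(f_1f_2)=f_1Lf_2+f_2Lf_1+2\Gamma(f_1,f_2)$ and the Cauchy--Schwarz inequality,
\[
L(\omega^2g^2)\ge\big(2\omega L\omega-6\Gamma(\omega,\omega)\big)g^2\qquad\text{in }\{y\ge0\}.
\]
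On $\{y=0\}$, the factor in parentheses equals
\[
2\zeta^3\big((\zeta^3)_{tt}+(\zeta^3)_y+C_1\zeta\big)-54\zeta^4\zeta_t^2\ge(2C_1-C)\zeta^4,
\]
which is nonnegative for a large $C_1$. Being smooth, the factor is then at least $-Cy$ in $\{y\ge0\}$. On the other hand, $yg^2\le C\Gamma(\phi,\phi)$ and $L(\phi^2)=2\Gamma(\phi,\phi)$. Thus, for a large $C_2$, the function $\Phi=\omega^2g^2+C_2\phi^2+y$ satisfies $L\Phi\ge1$.

It follows that $\Phi$ has no local maximum in $\{y>0\}$. It has none on $\{y=0\}$ either, since there we would have $L\Phi=\Phi_{tt}+\Phi_y\le0$. Its maximum over the closed half box is therefore attained where $\omega=0$. Hence $|g|\le C$ on $\{\zeta=1\}$, with $C$ depending only on the box and on $\zeta$. Since $L$ commutes with tangential derivatives, the estimate can be iterated, and \eqref{normal} completes the proof.
\end{proof}

\subsection{Improvement of flatness}

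Fix an integer $k\ge4$. We consider a local solution $u$ in $Q_1$ and a function $\Pi\in C^\infty(\overline Q_1)$ such that
\be\label{H}
|u-\Pi|\le\vep\ \text{ in }Q_1,\qquad\|N[\Pi]\|_{C^k(Q_1)}\le\delta\vep,\qquad\|\Pi-Z\|_{C^{k+2}(Q_1)}\le\delta,\qquad0<\vep\le\delta .
\ee
The main step is to approximate $(u-\Pi)/\vep$ by a solution of the linearized problem, uniformly across the free boundary. This is possible only after $u$ has been changed in the vacuum.

\begin{prop}\label{prop:approx}
There exist constants $C_j=C_j(d,\theta)$ such that, for every $\omega>0$, the following holds if $\delta$ is small enough. Under \eqref{H}, there are a function $\phi\in C^\infty(\overline Q_{1/2})$ and a solution $u'$ equivalent to $u$ in $Q_{1/2}$ such that
\[
L\phi=0\ \text{ in }\{y\ge0\},\qquad\|\phi\|_{C^j(Q_{1/2})}\le C_j\ \text{ for all }j,\qquad|u'-\Pi-\vep\phi|\le\omega\vep\ \text{ in }Q_{1/2}.
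\]
\end{prop}
\begin{proof}
Let $(u_n,\Pi_n,\vep_n)$ satisfy \eqref{H} with $\delta_n\to0$. It is enough to prove the conclusion for large $n$ along a subsequence. Set
\[
\phi_n=\vep_n^{-1}(u_n-\Pi_n),\qquad J_n=\vep_n^{-1}(A[u_n]-A[\Pi_n]).
\]
For any fixed smooth $\psi$, \eqref{H} and \eqref{lin} give, uniformly,
\be\label{barrier}
P[\Pi_n+\vep_n\psi]\to y,\qquad\partial_{x_d}P[\Pi_n+\vep_n\psi]\to1,\qquad\vep_n^{-1}N[\Pi_n+\vep_n\psi]\to-L\psi .
\ee
In particular, integrating first in $x_d$, we see that $\beta'(P[\Pi_n+\vep_n\psi])$ is bounded in $L^1(Q_1)$.

By Lemma \ref{lem:int}, along a subsequence, $\phi_n\to\phi$ in $C^2_{\rm loc}(Q_1\cap\{y>0\})$, with $|\phi|\le1$. Therefore $J_n\to A'[Z]\phi$ locally uniformly in that set.

\textbf{Step 1.} We show that no flux is lost at $\{y=0\}$. Take $\psi=-2$ in $Q_{3/4}$ and $\psi=2$ on $\partial Q_{4/5}$, and apply \eqref{compid} in $Q_{4/5}$ to $\Psi=\Pi_n+\vep_n\psi$. The set $E$ contains $Q_{3/4}$, where $\nabla\Psi=\nabla\Pi_n$. Writing $\cD_n=\cD[u_n,\Pi_n]$, we obtain from \eqref{barrier} that
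\be\label{cacc}
\int_{Q_{3/4}}\cD_n\le C\vep_n^2 .
\ee
Let $m$ be the density of $u_n$, and write $\bar P=P[\Pi_n]$, $\bar m=\beta(\bar P)$, and $z=u_n-\Pi_n$. For $0<s\le1$,
\[
|m-\bar m|\le s^{-1}\cD_n+\beta(\bar P+s)-\beta(\bar P-s),\qquad
m|Dz|\le s^{-1}\cD_n+s(\bar m+|m-\bar m|).
\]
The first inequality follows by distinguishing whether $|P[u_n]-\bar P|$ exceeds $s$, and the second from Young's inequality. Since $\vep_n|J_n|\le C|m-\bar m|+m|Dz|$, we get
\be\label{fluxbd}
\vep_n|J_n|\le Cs^{-1}\cD_n+C\big(\beta(\bar P+s)-\beta(\bar P-s)+s\beta(\bar P)\big).
\ee
Fix $h\in(0,1)$ and choose $s=\vep_nh^{-1/(2\theta)}$. Using $\bar P$ as a variable in place of $x_d$, we see that, for large $n$, the integral of the last term of \eqref{fluxbd} over $Q_{3/4}\cap\{y<h\}$ is at most $Cs\beta(2h)$. Together with \eqref{cacc}, this yields
\[
\limsup_{n\to\infty}\int_{Q_{3/4}\cap\{y<h\}}|J_n|\le Ch^{1/(2\theta)} .
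\]
Hence $J_n\to\mathbf 1_{y>0}A'[Z]\phi$ in $L^1(Q_{3/4})$. By \eqref{divA}, $\nabla\cdot J_n=-\vep_n^{-1}\beta'(\bar P)N[\Pi_n]\to0$ in $L^1$. In view of \eqref{lin}, $\phi$ satisfies the hypotheses of Lemma \ref{lem:linear} in $Q_{3/4}$. Extending it across $\{y=0\}$, we may assume that $\phi\in C^\infty(\overline Q_{2/3})$, with $\|\phi\|_{C^j}\le C_j$ for all $j$.

\textbf{Step 2.} We cut off $u_n$ by barriers. Let $\chi\ge0$ be smooth, with $\chi=0$ in $Q_{1/2}$ and $\chi\ge2+\|\phi\|_\infty$ on $\partial Q_{2/3}$. Let $C_*=1+\sup_{Q_{2/3}}(|L\phi|+|L\chi|)$. Fix $g\in C^\infty(\R)$ with $\frac12\le g\le4$ and $g(s)=2-s$ on $[-1,1]$. With $h=\omega/(4C_*)$, define
\[
\psi^\pm=\phi\pm\big(\chi+C_*h\,g(y/h)\big),\qquad\Psi_n^\pm=\Pi_n+\vep_n\psi^\pm .
\]
Since $Ly=1$, we have $\pm L\psi^\pm\le-1$ in $\{|y|\le h\}$. For large $n$, \eqref{barrier} then shows that
\[
\pm N[\Psi_n^\pm]>0\ \text{ in }\{|y|\le h\},\qquad P[\Psi_n^\pm]<0\ \text{ in }\{y\le-h\}.
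\]
Moreover, $\Psi_n^-<u_n<\Psi_n^+$ on $\partial Q_{2/3}$, by the choice of $\chi$. The same inequalities hold on $\overline Q_{2/3}\cap\{y\ge h\}$, where $\phi_n\to\phi$ uniformly.

By Lemma \ref{lem:comp}, applied in $Q_{2/3}\cap\{y<h\}$, the functions $\Psi_n^\pm$ satisfy the hypothesis of Lemma \ref{lem:cut} in $Q_{2/3}$. We obtain an equivalent solution $u'$ with $\Psi_n^-\le u'\le\Psi_n^+$. In $Q_{1/2}$, this means that $|u'-\Pi_n-\vep_n\phi|\le4C_*h\vep_n=\omega\vep_n$.
\end{proof}

We give the monomial $x^at^j$ the weight $2|a|+j$. Let $\mathbb P_j$ be the space spanned by the monomials of weight at most $j$, and let $\cJ_jf\in\mathbb P_j$ be the corresponding part of the Taylor expansion of $f$ at the origin. By Taylor's theorem, if $n\ge j+1$ and $\rho\le\frac12$,
\be\label{taylor}
\cJ_jf=0\quad\Longrightarrow\quad\|f(\rho^2\cdot,\rho\,\cdot)\|_{C^n(Q_2)}\le C_n\rho^{j+1}\|f\|_{C^n(Q_1)} .
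\ee
The operator $L$ lowers the weight by exactly two, and $L:\mathbb P_k\to\mathbb P_{k-2}$ is onto. Indeed, in the coordinates $(x',y,t)$ we have $L=\partial_t^2+L'$, where $L'$ acts only on $(x',y)$ and lowers the degree in those variables. If $\mathcal I$ denotes double integration in $t$, then $S=\sum_{i\ge0}(-\mathcal IL')^i\mathcal I$ is a right inverse of $L$.

\begin{lem}\label{lem:improve}
There exists $C=C(k)$ such that, for every $\rho\in(0,\frac14)$, the following holds if $\delta$ is small enough. Under \eqref{H}, there are $q\in\mathbb P_k$ with $\|q\|\le C$ and a solution $u'$ equivalent to $u$ in $Q_{2\rho}$ such that $\Pi'=\Pi+\vep q$ satisfies
\[
|u'-\Pi'|\le C\rho^{k+1}\vep\ \text{ in }Q_{2\rho},\qquad\cJ_{k-2}N[\Pi']=0,\qquad\|N[\Pi']\|_{C^k(Q_1)}\le C\delta\vep .
\]
\end{lem}
\begin{proof}
Apply Proposition \ref{prop:approx} with $\omega=\rho^{k+1}$, and let $q_0=\cJ_k\phi$. Then $Lq_0=\cJ_{k-2}L\phi=0$, and $|u'-\Pi-\vep q_0|\le C\rho^{k+1}\vep$ in $Q_{2\rho}$.

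Consider the polynomial map $\mathcal R:\mathbb P_k\to C^k(\overline Q_1)$ given by
\[
\mathcal R(q)=\vep^{-1}N[\Pi+\vep q]+Lq=\vep^{-1}N[\Pi]+(N'[\Pi]-N'[Z])q+O(\vep).
\]
By \eqref{H}, $\mathcal R$ and its differential are $O(\delta)$ on bounded sets. Hence the equation $q=q_0+S\cJ_{k-2}\mathcal R(q)$ has a solution with $\|q-q_0\|\le C\delta$. For this $q$,
\[
N[\Pi+\vep q]=\vep\big(\mathcal R(q)-\cJ_{k-2}\mathcal R(q)\big).
\]
All three conclusions follow, provided that $\delta\le\rho^{k+1}$.
\end{proof}

\subsection{Iteration and proof of Theorem \ref{thm:flat}}

Since the location of the free boundary is not known in advance, we iterate at an arbitrary point, and stop when that point is seen to lie in one of the two phases. Given a local solution $u$, let $G$ be the open set of points near which $u$ is smooth and $P[u]>0$. Equivalent solutions have the same set $G$, and they agree on it.

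\begin{prop}\label{prop:iter}
Let $k\ge4$. There exist $\bar\vep,C>0$, depending on $k$, with the following property. Let $u$ be a local solution in $Q_1$, and let $\Pi\in C^\infty(\overline Q_1)$ satisfy
\[
N[\Pi]=0,\qquad\Pi(0)=0,\qquad D\Pi(0)=0,\qquad\|\Pi-Z\|_{C^{k+2}(Q_1)}\le\bar\vep,\qquad|u-\Pi|\le\vep\le\bar\vep .
\]
If $0\notin\overline G$, then $m=0$ a.e.\ near $0$. If $0\in G$, then $G$ contains the Euclidean ball of radius $P[u](0)/C$ about $0$, and $|\nabla^l(u-\Pi)(0)|\le C\vep$ whenever $2l<k$.
\end{prop}
\begin{proof}
We choose first $\rho=\rho(k)$ small, then $\delta\le\rho^{k+1}$ as in Lemma \ref{lem:improve}, and finally $\bar\vep$. Set $\vep_j=\rho^{(k-3)j}\vep$. Starting from $(u,\Pi)$, we construct local solutions $u_j$ and smooth functions $\Pi_j$ in $Q_1$ such that, with $c_j=P[\Pi_j](0)$,
\begin{gather}
|u_j-\Pi_j|\le\vep_j,\qquad\|N[\Pi_j]\|_{C^k}\le\delta\vep_j,\qquad\Pi_j(0)=0,\qquad D\Pi_j(0)=0,\label{ind1}\\
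\|\Pi_j-Z+c_jt\|_{C^{k+2}}\le\delta/2,\qquad|c_j|\le1 .\label{ind2}
\end{gather}
The construction stops at the first $j$ for which $|c_j|>\delta/2$.

\textbf{Step 1.} Suppose that $|c_j|\le\delta/2$. Then \eqref{H} holds, and Lemma \ref{lem:improve} provides $u'$ and $\Pi'=\Pi_j+\vep_jq_j$. Let $V_j=D\Pi'(0)$, so that $|V_j|\le C\vep_j\le\rho$. In the notation of \eqref{symm}, define
\[
u_{j+1}=\big((u')^{V_j}-\Pi'(0)\big)_\rho,\qquad\Pi_{j+1}=\big((\Pi')^{V_j}-\Pi'(0)\big)_\rho .
\]
The underlying change of variables maps $Q_1$ into $Q_{2\rho}$. By Lemma \ref{lem:improve} and \eqref{taylor},
\[
|u_{j+1}-\Pi_{j+1}|\le C\rho^{k-2}\vep_j,\qquad\|N[\Pi_{j+1}]\|_{C^k}\le C\rho^{k-2}\delta\vep_j,
\]
with $C=C(k)$. Choosing $\rho\le1/C$, we obtain \eqref{ind1} for $j+1$. Also $|c_{j+1}|\le\rho^{-2}(\delta/2+C\vep_j)\le1$.

To complete the proof of \eqref{ind2}, let $[f]$ be the largest sup norm in $Q_1$ of a derivative $\partial_x^a\partial_t^if$ with $2|a|+i\ge3$ and $|a|+i\le k+2$. This seminorm vanishes on $\mathbb P_2$, and it does not increase under $f\mapsto f_\rho$. The substitution $x\mapsto x-Vt$ replaces $\partial_t$ by $\partial_t-V\cdot D$, so it costs at most a factor $1+C|V|$. Finally, $Z^V-Z\in\mathbb P_2$. Hence $s_j=[\Pi_j-Z]$ satisfies
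\[
s_{j+1}\le(1+C\vep_j)(s_j+C\vep_j).
\]
Since $\sum_j\vep_j\le2\bar\vep$, it follows that $s_{j+1}\le C\bar\vep$, with $C$ independent of $j$.

Let $f=\Pi_{j+1}-Z+c_{j+1}t$. The only derivatives not controlled by $[f]$ are $f$, $Df$, $f_t$, and $f_{tt}$. The first three vanish at the origin. For the last one, \eqref{Nexp} gives
\[
|f_{tt}(0)|=\big|N[\Pi_{j+1}](0)+\theta c_{j+1}\Delta f(0)\big|\le C\bar\vep .
\]
Therefore $\|f\|_{C^{k+2}}\le C([f]+|f_{tt}(0)|)\le C\bar\vep\le\delta/2$, as required.

\textbf{Step 2.} The coordinates of stage $j$ are obtained from the original ones by a linear map
\[
\Xi_j(x,t)=\big(\rho^{-2j}(x+\tilde V_jt),\,\rho^{-j}t\big),\qquad\tilde V_j=\sum_{i<j}\rho^iV_i,\qquad\|\Xi_j\|\le C\rho^{-2j}.
\]
Suppose that the construction never stops. At every stage, Lemma \ref{lem:int} applies in the balls of radius $\frac18$ about $(\pm\frac12e_d,0)$. Thus every neighborhood of the origin contains points of $G$, as well as an open set where $m=0$. Hence $0\in\partial G$, and there is nothing to prove.

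Suppose now that it stops at stage $j$. By \eqref{ind2}, $|P[\Pi_j]|\ge\delta/4$ in a ball $B$ about $0$ whose radius depends only on $\delta$. If $\bar\vep$ is small, Lemma \ref{lem:int} applies in $B$. When $c_j<0$, it gives $m=0$ near $0$. When $c_j>0$, it gives $\Xi_j^{-1}(\frac12B)\subset G$ and $\|u_j-\Pi_j\|_{C^k(\frac12B)}\le C\vep_j$. In this case $G$ contains a ball of radius $\rho^{2j}/C$ about $0$, while $P[u](0)=\rho^{2j}P[u_j](0)\le C\rho^{2j}$. Moreover, near the origin,
\[
u-\Pi=\sum_{i<j}\rho^{3i}\vep_i\,q_i\circ\Xi_i+\rho^{3j}(u_j-\Pi_j)\circ\Xi_j .
\]
Since $\rho^{3i}\vep_i=\rho^{ki}\vep$, we conclude that $|\nabla^l(u-\Pi)(0)|\le C\vep\sum_{i\geq0}\rho^{(k-2l)i}\le C\vep$ for $2l<k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We begin with a normalization. Let $\Psi\in C^n$, $n\ge4$, and let $X_0$ be a point where $N[\Psi]$ and $\nabla N[\Psi]$ vanish and $DP[\Psi]\ne0$. By the symmetries of Section \ref{sec:prelim}, we can arrange that $X_0=0$, $\Psi(0)=0$, $D\Psi(0)=0$, and $DP[\Psi](0)=e_d$. Let $c=P[\Psi](0)$. The relations $N=\partial_tN=0$ then give, at the origin,
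\[
\Psi_t=-c,\qquad D\Psi_t=-e_d,\qquad\Psi_{tt}=-\theta c\Delta\Psi,\qquad\Psi_{ttt}=2+\theta\Psi_{tt}\Delta\Psi-\theta c\Delta\Psi_t .
\]
Thus $\cJ_3\Psi=Z+O(|c|)$, and \eqref{taylor} yields, for small $r$,
\be\label{normalize}
\|\Psi_r-Z\|_{C^n(Q_1)}\le C(r+|c|r^{-2}).
\ee
Here $C$ depends only on a $C^n$ bound for $\Psi$ near $X_0$ and a lower bound for $|DP[\Psi](X_0)|$.

Next, cover $\overline{\Omega'}\cap\{P[U]=0\}$ by finitely many open boxes $O_i\Subset\Omega$. We choose them so that, after a rotation in $x$, $\partial_{x_d}P[U]>0$ in $\overline O_i$, with $P[U]>0$ on the top face and $P[U]<0$ on the bottom face. Let $\Omega''\Subset\Omega$ be an open set containing $\overline{\Omega'}$ and every $\overline O_i$. In Steps 1 and 2, we fix $k\ge2$ and prove the theorem with $W^{k,\infty}$ in place of $C^\infty$, for $\vep$ below a threshold $\vep_{(k)}$.

\textbf{Step 1.} We claim that, for small $h>0$ and for $\vep$ small depending on $h$ and $k$, the following holds in $\Omega''$:
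\begin{itemize}
\item[(a)] $m=0$ a.e.\ outside $\overline G$;
\item[(b)] if $X\in G$, then $|\nabla^l(u-U)(X)|\le C\vep$ for $l\le k$, and $G$ contains the ball of radius $P[u](X)/C$ about $X$;
\item[(c)] $\{P[U]>h\}\subset G$, and $\{P[U]<-h\}$ does not meet $\overline G$.
\end{itemize}
At points where $|P[U]|>h$, this is Lemma \ref{lem:int}. At the remaining points, $|DP[U]|$ is bounded below. There we normalize $U$ as above and apply the same transformations to $u$. Choose $r$ small, then $h$, and then $\vep$. By \eqref{normalize}, the pair $(u_r,U_r)$ satisfies the hypotheses of Proposition \ref{prop:iter} at order $2k+1$, with flatness $Cr^{-3}\vep$. This proves the claim. We also take $h$ so small that $|P[U]|>h$ on the top and bottom faces of the boxes, and on $\overline{\Omega'}\setminus\bigcup_iO_i$.

\textbf{Step 2.} By (b), we have $|\nabla P[u]|\le C$ and $\partial_{x_d}P[u]\ge1/C$ in $G\cap O_i$. Consider a segment in $O_i$ that starts in $G$ and whose direction lies in a fixed narrow cone around $e_d$. As long as it stays in $G$, the pressure increases along it. By the second part of (b), it therefore never leaves $G$. Together with (c), this shows that $G\cap O_i$ is the region above a Lipschitz graph $x_d=\varphi_i(x',t)$, with a uniform Lipschitz constant. By (b), $P[u]$ tends to zero at the graph. Since the graph is a null set, (a) gives $m=0$ a.e.\ outside $G$.

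We now extend $u-U$ from $G$, using a partition of unity and Stein's extension operator for Lipschitz epigraphs \cite[Ch.~VI, \S3]{Stein}. This operator is the same for all $k$, and its norm on $W^{k,\infty}$ depends only on $k$, $d$, and the Lipschitz constant. We obtain $\tilde u$ with $\tilde u=u$ in $G\cap\Omega'$ and $\|\tilde u-U\|_{W^{k,\infty}}\le C\vep$. We use a partition that sums to one on $\overline{\Omega'}$ and on the closed boxes, which is possible after carrying out the argument above in slightly larger boxes. Then, in each box, $P[\tilde u]$ vanishes on the graph and $\partial_{x_d}P[\tilde u]>0$. Away from the boxes, $P[\tilde u]$ has the sign of $P[U]$. Hence $m^\theta=(P[\tilde u])_+$ in $\Omega'$. In particular, $\tilde u$ is a local solution equivalent to $u$.

\textbf{Step 3.} We remove the dependence of the threshold on $k$. Choose $\vep_0\le\vep_{(5)}$ so small that Steps 1 and 2, with $k=5$, also produce an extension $\tilde u$ in a fixed neighborhood of $\overline{\Omega''}$. This extension is bounded in $C^4$. Since $N[\tilde u]=0$ in $G$, both $N[\tilde u]$ and its gradient vanish on $\partial G$. We may therefore normalize $\tilde u$ at any point of $\partial G$ near $\overline{\Omega''}$, with $c=0$. By \eqref{normalize}, $|\tilde u_r-Z|\le Cr$ in $Q_1$.

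Given $k$, take $r=r_k$ so small that Step 1, at order $k$, applies to $\tilde u_r$ and the reference solution $Z$, with $\Omega=Q_1$ and $\Omega'=Q_{1/2}$. This gives $|\nabla^lu|\le C_k$ for $1\le l\le k$ at the points of $G\cap\Omega''$ within a distance $c_k>0$ of $\partial G$. At the other points of $G\cap\Omega''$, the pressure is bounded below in terms of $c_k$, and the same bound follows from the Schauder estimates.

Consequently, the derivative estimate in (b) holds for all $\vep\le\vep_0$ and all $k$. For $\vep\le\vep_{(k)}$ it was proved in Step 1, and for larger $\vep$ it follows from $C_k\le(C_k/\vep_{(k)})\vep$. As the extension operator does not depend on $k$, the proof is complete.
\end{proof}

\section{Estimates for minimizing curves}\label{sec:est}

Throughout this section, $(m,v)$ is a minimizing curve on $[0,T]$, represented by $\Q$, and $p=m^\theta$. The class of minimizing curves is invariant under the scaling
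\be\label{scaling}
m\mapsto\ell^{d\alpha}m(\ell^\alpha x,\ell t),\qquad v\mapsto\ell^{1-\alpha}v(\ell^\alpha x,\ell t),
\ee
which fixes $\cM$ and replaces $(R,T,\Lambda)$ in \eqref{data} by $(R/\ell^\alpha,T/\ell,\Lambda)$.

\subsection{Rates for the density}

The following displacement convexity inequality is known for smooth solutions \cite{GoSe}. Its use in a Moser iteration comes from \cite{LaSa} (see also \cite{Porretta}). We need it in the whole space, with constants independent of the data. The proof uses the perturbation by a gradient flow introduced in \cite{DaSa} (see also \cite{MTV}).

\begin{lem}\label{lem:displ}
Let $q\ge1+\theta$, and assume that $m\in L^q_{\rm loc}((0,T);L^q(\R^d))$. For $0\le\zeta\in C_c^\infty(0,T)$,
\be\label{displ}
\frac{4\theta q(q-1)}{(q+\theta)^2}\iint\zeta\,\big|Dm^{\frac{q+\theta}2}\big|^2\le\iint\ddot\zeta\,m^q .
\ee
\end{lem}
\begin{proof}
Let $S_s$ be the semigroup of $\partial_s\rho=\Delta\rho^q$. It is the gradient flow in $\cP_2$ of $\cE(\rho)=\frac1{q-1}\int\rho^q$. It contracts $W_2$, decreases $\cE$, and satisfies
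\begin{gather}
\tfrac12W_2^2(S_s\rho,\rho')-\tfrac12W_2^2(\rho,\rho')\le s\big(\cE(\rho')-\cE(S_s\rho)\big),\label{evi}\\
\cF(\rho)-\cF(S_s\rho)\ge\frac{4\theta q}{(q+\theta)^2}\int_0^s\!\!\int\big|D(S_r\rho)^{\frac{q+\theta}2}\big|^2\,dx\,dr\label{dissip}
\end{gather}
(see \cite[Thms.~4.0.4, 11.2.5]{AGS} and \cite[Chs.~5, 9]{Vazquez}).

Let $g=\vep\zeta$ and $\tilde m(t)=S_{g(t)}m(t)$. Given two times $t,t'$, we use the contraction property up to the smaller of $g(t)$ and $g(t')$, and then \eqref{evi}. This gives
\[
\tfrac12W_2^2(\tilde m(t),\tilde m(t'))\le\tfrac12W_2^2(m(t),m(t'))-\big(g(t')-g(t)\big)\big(\cE(\tilde m(t'))-\cE(\tilde m(t))\big).
\]
Take $t'=t+h$, divide by $h^2$, and integrate over a compact interval whose interior contains $\supp\zeta$. After a discrete integration by parts, the last term converges to $\int\ddot g\,\cE(\tilde m)$ as $h\to0$. A continuous curve whose difference quotients are bounded in $L^2$ is absolutely continuous \cite[Lem.~1]{Lisini}. Hence $\tilde m$ has a velocity field $\tilde v$ with
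\[
\frac12\iint|\tilde v|^2\tilde m\le\frac12\iint|v|^2m+\vep\int\ddot\zeta\,\cE(\tilde m).
\]
By minimality, $\int(\cF(m)-\cF(\tilde m))\le\vep\int\ddot\zeta\,\cE(\tilde m)$. We divide by $\vep$ and let $\vep\to0$. On the right, $\cE(\tilde m)\uparrow\cE(m)$. On the left, we use \eqref{dissip}, the lower semicontinuity of the Dirichlet integral, and Fatou's lemma.
\end{proof}

\begin{prop}[Smoothing effect]\label{prop:linfty}
There exists $C=C(d,\theta)$ such that
\be\label{linfty}
\|m(t)\|_\infty\le C\min(t,T-t)^{-d\alpha},\qquad0<t<T .
\ee
\end{prop}
\begin{proof}
Let $q$ be as in Lemma \ref{lem:displ}. Let $J'\subset J\Subset(0,T)$ be intervals whose endpoints are at a distance $\delta\le1$. By \eqref{displ}, $t\mapsto\int m^q$ agrees a.e.\ with a convex function, and the constant on the left of \eqref{displ} is bounded below independently of $q$. Therefore
\[
\operatorname*{ess\,sup}_{J'}\int m^q+\int_{J'}\!\int\big|Dm^{\frac{q+\theta}2}\big|^2\le C\delta^{-2}\int_J\!\int m^q .
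\]
We apply the Gagliardo--Nirenberg inequality $\int f^{2+2r/d}\le C\int|Df|^2\,(\int f^r)^{2/d}$ with $f=m^{(q+\theta)/2}$ and $r=2q/(q+\theta)\in(1,2)$. Writing $\chi=1+2/d$, we obtain
\[
\int_{J'}\!\int m^{\chi q+\theta}\le\Big(C\delta^{-2}\int_J\!\int m^q\Big)^\chi .
\]
We iterate from $q_0=1+\theta$, for which the integrability holds because the action is locally finite. The exponents satisfy $q_n+d\theta/2=\chi^n(q_0+d\theta/2)$. If $[t-1,t+1]\subset(0,T)$, Moser's iteration gives
\[
\|m(t)\|_\infty^{1+\theta+d\theta/2}\le C\int_{t-1}^{t+1}\!\!\int m^{1+\theta}\le C\sup_{|s-t|\le1}\|m(s)\|_\infty^\theta .
\]
This holds for every such $t$, by the weak lower semicontinuity of the norm. After rescaling by \eqref{scaling}, we see that $m$ is bounded locally in time, and that
\[
\delta^{d\alpha}\|m(t)\|_\infty\le C\Big(\delta^{d\alpha}\sup_{|s-t|\le\delta}\|m(s)\|_\infty\Big)^\vartheta,\qquad\vartheta=\frac\theta{1+\theta+d\theta/2}<1 .
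\]
For $J\Subset(0,T)$, let $H=\sup_{t\in J}\operatorname{dist}(t,\partial J)^{d\alpha}\|m(t)\|_\infty<\infty$. Taking $\delta=\frac12\operatorname{dist}(t,\partial J)$, we get $H\le CH^\vartheta$, so that $H\le C$. We conclude by letting $J$ increase to $(0,T)$.
\end{proof}

A consequence is that \eqref{firstvar} holds for $0<s<t<T$ and for every curve $(m',v')$ with bounded density that joins $m(s)$ to $m(t)$. To see this, compare $(m,mv)$ with $(1-\vep)(m,mv)+\vep(m',m'v')$, use the convexity of the kinetic energy, and let $\vep\to0$.

\subsection{Rates for the trajectories}

Translating $m(t)$ by a path $\xi(t)$ changes the action by $\int(\dot\xi\cdot\dot{\bar x}+\frac12|\dot\xi|^2)$. It follows that the barycenter $\bar x$ is affine, and that translation by $-\bar x$ preserves minimality. Moreover, the interval $I$ of Theorem \ref{thm:main} is empty if $R>\Lambda T^\alpha$. Until the end of Section \ref{sec:main}, we may thus assume that
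\be\label{standing}
\bar x\equiv0,\qquad\supp m_0\subset\overline B_R,\qquad\supp m_T\subset\overline B_{\Lambda T^\alpha},\qquad R\le\Lambda T^\alpha,
\ee
and we allow constants to depend on $\Lambda$.

\begin{prop}[Finite speed of propagation]\label{prop:paths}
$\Q$-almost every path extends continuously to $[0,T]$, with $\gamma(0)\in\supp m_0$ and $|\gamma|\le CT^\alpha$, and satisfies
\be\label{paths}
|\gamma(t)-\gamma(0)|\le Ct^\alpha,\qquad\int_{t/2}^t|\dot\gamma|^2\le Ct^{2\alpha-1},\qquad0<t\le T/2 .
\ee
\end{prop}
\begin{proof}
Fix $0<s<t<T$ and a Borel set $E$ of paths. On $[s,t]$, replace $\Q|_E$ by the displacement interpolation between its marginals at times $s$ and $t$. These marginals are bounded, and hence so is the interpolation \cite{McCann}. From \eqref{firstvar} and $p\ge0$,
\[
\int_E\int_s^t\frac12|\dot\gamma|^2\,dr\,d\Q\le\int_E\Big(\frac{|\gamma(t)-\gamma(s)|^2}{2(t-s)}+\int_s^t\|p(r)\|_\infty\,dr\Big)d\Q .
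\]
Let $V_{s,t}$ be the mean of $\dot\gamma$ over $[s,t]$. Since $E$ is arbitrary, almost every path satisfies
\be\label{bmo}
\int_s^t|\dot\gamma-V_{s,t}|^2\le2\int_s^t\|p(r)\|_\infty\,dr,
\ee
first for rational $s,t$, and then for all $s,t$.

By \eqref{linfty}, $\|p(r)\|_\infty\le C\min(r,T-r)^{2\alpha-2}$. Hence $|V_{t/4,t/2}-V_{t/2,t}|\le Ct^{\alpha-1}$ for $t\le T/2$. Likewise, $V=V_{T/4,3T/4}$ satisfies $|V-V_{T/4,T/2}|\le CT^{\alpha-1}$. Summing over dyadic intervals and using $0<\alpha<1$, we find
\be\label{drift}
\int_{t/2}^t|\dot\gamma-V|^2\le Ct^{2\alpha-1},\qquad\int_0^t|\dot\gamma-V|\le Ct^\alpha,\qquad t\le T/2,
\ee
together with the symmetric bounds near $T$. So $\gamma$ has limits at both ends, and their laws are $m_0$ and $m_T$. Up to this point we have not used \eqref{standing}. It now gives $|V|T\le R+\Lambda T^\alpha+CT^\alpha\le CT^\alpha$, and the result follows from \eqref{drift}.
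\end{proof}

\subsection{Construction of the value function}

\begin{prop}\label{prop:u}
There exists a local solution $u$ in $\R^d\times(0,T)$ with density $m$, such that $Du=-v$ a.e.\ on $\{m>0\}$. If $\ell\ge2$, $R\le1$, and $T\ge4\ell$, then the modulus of continuity of $u$ and the $L^{r_0}$ norm of $\nabla u$ on $B_\ell\times(1/\ell,\ell)$ are bounded in terms of $\ell$ and $\Lambda$.
\end{prop}
\begin{proof}
\textbf{Step 1.} We solve a regularized control problem. The random shift of trajectories used here is a familiar device (cf.\ \cite{AF}). Fix $0<s_0<s_1<T$ and an even mollifier $\xi_\vep$ in $x$. By mollifying $p*\xi_\vep$ in time on a sufficiently small scale, we find a smooth $f_\vep\ge0$ with
\[
\int_{s_0}^{s_1}\|f_\vep-p*\xi_\vep\|_\infty\,dt\le\vep .
\]
Let $c_\vep(x,t;x')$ be the least value of $\int_t^{s_1}(\frac12|\dot\gamma|^2+f_\vep(\gamma,s))\,ds$ over paths from $x$ to $x'$. Let $\mathcal C_\vep$ be the optimal cost of transporting $m(s_0)$ to $m(s_1)$ for the cost function $c_\vep(\cdot,s_0;\cdot)$. We claim that
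\be\label{Ceps}
\liminf_{\vep\to0}\mathcal C_\vep\ge\int_{s_0}^{s_1}\!\!\int\Big(\frac12|v|^2+p\Big)m .
\ee
On a slightly larger interval, take a random path that follows $\Q$ outside $[s_0,s_1]$ and an optimal dynamical plan for $\mathcal C_\vep$ inside. Add to it $\vep g(t)z$, where $z$ is independent with law $\xi_1$, and $g$ is Lipschitz, equals $1$ on $[s_0,s_1]$, and vanishes at the ends of the larger interval. The resulting marginals are bounded, so \eqref{firstvar} applies. The contribution of $[s_0,s_1]$ to its right-hand side is at most $\mathcal C_\vep+\vep$. The contribution of the two outer intervals is at most that of $(m,v)$ plus $o(1)$. This proves \eqref{Ceps}.

By Kantorovich duality \cite[Thm.~5.10]{Villani}, there is a continuous function $g_\vep$ on $\supp m(s_1)$ such that
\[
u_\vep(x,t)=\min_{x'\in\supp m(s_1)}\big(c_\vep(x,t;x')+g_\vep(x')\big),\qquad a_\vep(t)=\int u_\vep(\cdot,t)\,m(t)
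\]
satisfy $a_\vep(s_0)-\int g_\vep\,m(s_1)=\mathcal C_\vep$. For $t<s_1$, $u_\vep$ is a locally Lipschitz viscosity solution of $P[u_\vep]=f_\vep$. The continuity equation gives
\be\label{aeps}
a_\vep(s)-a_\vep(t)=\int_s^t\!\!\int\Big(f_\vep+\frac12|v|^2-\frac12|v+Du_\vep|^2\Big)m .
\ee
Using the paths of $\Q$ as competitors, we have $\limsup_{t\to s_1}a_\vep(t)\le\int g_\vep\,m(s_1)$. Hence \eqref{Ceps} and \eqref{aeps} imply that $\int_{s_0}^{s_1}\!\int|v+Du_\vep|^2m\to0$.

Letting $[s_0,s_1]$ exhaust $(0,T)$, we extract a diagonal sequence $(u_n,f_n,a_n)$. Locally in time, the $f_n$ are bounded, $f_n\to p$ in $L^1$, and $Du_n\to-v$ in $L^2(m\,dx\,dt)$.

\textbf{Step 2.} We prove local estimates. Fix a compact time interval, and let $\delta>0$ be such that its $3\delta$-neighborhood is compactly contained in $(0,T)$. On this neighborhood, $f_n\le C$ and $\supp m\subset B_C$. After subtracting a constant from $u_n$, \eqref{aeps} also gives $|a_n|\le C$. Comparison with straight lines yields
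\be\label{straight}
u_n(x,s)\le u_n(x',t)+\frac{|x-x'|^2}{2(t-s)}+C(t-s),\qquad s<t .
\ee
Integrating this against $m$ in one of the two variables, we obtain
\[
u_n(x,t)\le C+\frac{(|x|+C)^2}{2\delta},\qquad u_n(x,t)\ge-C-\frac{(|x|+C)^2}{4\delta},
\]
where the first bound uses the time $t+\delta$ and the second uses $t-2\delta$. Thus $u_n$ is locally bounded, and Theorem \ref{thm:cpt} bounds $\partial_tu_n$ in $L^{r_0}_{\rm loc}$ and $Du_n$ in $L^{2r_0}_{\rm loc}$.

Let $\gamma$ be an optimal path for $u_n(x,t)$, with $x$ in a bounded set. Then
\[
\frac{|\gamma(t+\delta)-x|^2}{2\delta}\le u_n(x,t)-u_n(\gamma(t+\delta),t+\delta)\le C+\frac{(|\gamma(t+\delta)|+C)^2}{4\delta},
\]
so its mean velocity on $[t,t+\delta]$ is bounded. By optimality, $\gamma$ satisfies \eqref{bmo} with $f_n$ in place of $p$. Hence the mean velocity changes by at most $C$ each time the interval is halved, and $|\gamma(t+2h)-x|\le Ch|\log h|$ for small $h$. If $|x'-x|+|s-t|\le h$, then \eqref{straight} gives
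\[
u_n(x',s)\le u_n(\gamma(t+2h),t+2h)+Ch\log^2h\le u_n(x,t)+Ch\log^2h .
\]
This is a uniform modulus of continuity. In the setting of the last assertion of the proposition, Propositions \ref{prop:linfty} and \ref{prop:paths} show that all these constants depend only on $\ell$ and $\Lambda$.

\textbf{Step 3.} Up to additive constants and a subsequence, $u_n\to u$ locally uniformly, and the derivatives converge weakly. By convexity, $P[u]\le p$ a.e. On $\{m>0\}$ we have, locally in measure, $Du_n\to-v$ and $\partial_tu_n=\frac12|Du_n|^2-f_n\to\frac12|v|^2-p$. Thus $Du=-v$ and $P[u]=p$ on that set. It follows that $m=\beta(P[u])$.
\end{proof}

\section{Regularity and convergence for the planning problem}\label{sec:main}

We continue to assume \eqref{standing}. Following \cite{Mu2}, we set $t=e^\tau$ and $x=t^\alpha\eta$, and we define the continuous rescaling
\[
\mu(\eta,\tau)=t^{d\alpha}m(x,t),\qquad\hat v(\eta,\tau)=t^{1-\alpha}v(x,t)-\alpha\eta .
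\]
Then $\mu_\tau+\dv(\mu\hat v)=0$, and $\pi=\mu^\theta$ in \eqref{resc}.

\subsection{Convergence in energy}

Consider the relative energy
\[
\cH(\mu)=\int\big(F(\mu)-F(M)-P_*(\mu-M)\big)\,d\eta\ \ge\ \int\big(F(\mu)-F(M)-F'(M)(\mu-M)\big)\,d\eta\ \ge\ 0 .
\]
Up to a constant, it equals $\cF(\mu)+\frac\lambda2\int|\eta|^2\mu$. It is therefore $\lambda$-convex along Wasserstein geodesics \cite{McCann,AGS}. Since $M$ is its minimizer,
\be\label{tal}
\tfrac\lambda2W_2^2(\mu,M)\le\cH(\mu).
\ee

\begin{lem}\label{lem:energy}
There exists $c>0$ with the following property. Let $\ell\geq1$, let $n$ be large depending on $\ell$, and assume that $R\le e^{-\alpha n}$ and $T\ge2e^n$. Then
\[
\int_{-\ell}^\ell\Big(\frac12\int|\hat v|^2\mu+\cH(\mu)\Big)d\tau\le C_\ell\,e^{-cn}.
\]
\end{lem}
\begin{proof}
Set $H(\tau)=e^{b\tau}\cH(\mu(\tau))$ and $g(\tau)=H(\tau)+\frac12e^{b\tau}\int|\hat v|^2\mu$. In the action, we expand $|\hat v+\alpha\eta|^2$ and integrate the cross term by parts, using $\int\eta\cdot\hat v\,\mu=\frac d{d\tau}\frac12\int|\eta|^2\mu$ and $\alpha^2-\alpha b=\lambda$. This shows that the action on $[e^{\tau_1},e^{\tau_2}]$ equals $\int_{\tau_1}^{\tau_2}g$, plus terms that depend only on the endpoints. Hence $(\mu,\hat v)$ minimizes $\int_{\tau_1}^{\tau_2}g$.

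Let $\tau_2-\tau_1\ge2/\lambda$. We use the competitor that travels from $\mu(\tau_1)$ to $M$ along a geodesic in time $1/\lambda$, waits there, and then travels to $\mu(\tau_2)$ in the same way. By the convexity of $\cH$ and \eqref{tal},
\[
\int_{\tau_1}^{\tau_2}g\le c_-H(\tau_1)+c_+H(\tau_2),\qquad c_\pm=\int_0^{1/\lambda}e^{\mp bs}(1-\lambda s+\lambda)\,ds .
\]
The essential point is that $\pm bc_\pm<1$. This is clear if $\pm b\le0$. Otherwise, since $|b|<1$,
\[
|b|c_\pm=1-\lambda\big(|b|^{-1}-1\big)\big(1-e^{-|b|/\lambda}\big)<1 .
\]
Fix $c'_\pm>c_\pm$ with $\pm bc'_\pm<1$.

Let $\tau_*$ minimize the lower semicontinuous function $H$ over $[-n,n]$. Suppose that $\tau_*<\ell$, and let $\Phi(\tau)=\int_{\tau_*}^\tau g$. Since $H(\tau_*)\le\Phi(\tau)/(\tau-\tau_*)$, the term $c_-H(\tau_*)$ can be absorbed once $\tau-\tau_*$ exceeds a constant $\ell_0=\ell_0(d,\theta)$. Thus
\[
\Phi\le c'_+H\ \text{ on }[\ell+\ell_0,n],\qquad H\le\Phi'\ \text{ a.e.}
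\]
By Propositions \ref{prop:linfty} and \ref{prop:paths}, $\cH(\mu(\tau))\le C$ on $[-n,n]$. Therefore
\[
\Phi(\ell+\ell_0)\le e^{-(n-\ell-\ell_0)/c'_+}\,c'_+H(n)\le C_\ell\,e^{-(1/c'_+-b)n}.
\]
Symmetrically, if $\tau_*>-\ell$, then $\int_{-\ell-\ell_0}^{\tau_*}g\le C_\ell\,e^{-(1/c'_-+b)n}$. Both rates are positive, and the intervals so obtained cover $[-\ell,\ell]$.
\end{proof}

\subsection{Flatness and eventual regularity}

Convergence in energy does not prevent a small amount of mass from lying far from the support of $\cM$. We rule this out by using the convexity of that support in space-time.

\begin{prop}\label{prop:flat}
For every $\vep>0$ there exists $K=K(\vep,\Lambda)$ with the following property. If $R\le K^{-\alpha}$ and $T\ge K$, there is a local solution $u$ in $\R^d\times(e^{-3},e^3)$ with density $m$, such that $Du=-v$ on $\{m>0\}$ and $|u-\cU|\le\vep$.
\end{prop}
\begin{proof}
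Let $(m_n,v_n)$ be any sequence of minimizing curves satisfying \eqref{standing}, with $R_n\le e^{-\alpha n}$ and $T_n\ge2e^n$. It suffices to prove the conclusion for large $n$ along a subsequence. Let $u_n$ be given by Proposition \ref{prop:u}, with $u_n(0,1)=0$. We may assume that $u_n\to u_\infty$ locally uniformly in $\R^d\times(0,\infty)$, and weakly in $W^{1,r_0}_{\rm loc}$. Let $\Sigma=\{|x|\le R_*t^\alpha\}$.

The densities $m_n$ and their supports are bounded locally in time. By Lemma \ref{lem:energy} and the strict convexity of $F$, we have $m_n\to\cM$ and $m_n|Du_n-D\cU|^2\to0$ in $L^1_{\rm loc}$. Since $P[u_n]=m_n^\theta$ where $m_n>0$, it follows that $\nabla u_n\to\nabla\cU$ locally in measure in $\Sigma$. Hence
\be\label{uinfty}
u_\infty=\cU\quad\text{in }\Sigma .
\ee
Outside $\Sigma$, convexity gives $P[u_\infty]\le0$ a.e. By mollification,
\be\label{free}
u_\infty(x,s)-u_\infty(x',t)\le\frac{|x-x'|^2}{2(t-s)}
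\ee
whenever $s<t$ and the segment from $(x,s)$ to $(x',t)$ avoids $\Sigma$.

We claim that every limit point $(x_0,t_0)$ of the sets $\supp m_n$, with $t_0>0$, belongs to $\Sigma$. There are paths $\gamma_n$ satisfying \eqref{calib} and \eqref{paths} whose graphs approach this point. Along a subsequence, they converge locally uniformly and weakly in $H^1_{\rm loc}(0,\infty)$ to a path $\gamma$ with
\[
\gamma(t_0)=x_0,\qquad|\gamma(t)|\le Ct^\alpha,\qquad u_\infty(\gamma(s),s)-u_\infty(\gamma(t),t)\ge\frac12\int_s^t|\dot\gamma|^2 .
\]
Suppose that $f(t)=|\gamma(t)|-R_*t^\alpha$ is positive at $t_0$, and let $(t_-,t_+)$ be the component of $\{f>0\}$ containing $t_0$. Comparing with \eqref{free} on short intervals, we see that $\gamma$ is affine on $(t_-,t_+)$. Hence $f$ is convex there. Moreover, $f$ tends to zero at every finite endpoint, including the case $t_-=0$. This forces $t_+=\infty$. But then $|\gamma(t)|\le Ct^\alpha$ implies that $\gamma$ is constant on $(t_-,\infty)$, so that $f\to-\infty$. This contradiction proves the claim.

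By the claim, \eqref{uinfty}, and the uniform bound on the supports,
\[
\sup\big\{|u_n-\cU|(x,t):\ (x,t)\in\Sigma\cup\supp m_n,\ e^{-3}\le t\le e^3\big\}\to0 .
\]
Since $\{P[\cU]>0\}\subset\Sigma$, part 2 of Lemma \ref{lem:cut} completes the proof.
\end{proof}

We define $w$ by
\[
u(x,t)=\cU(x,t)+t^bw(\eta,\tau).
\]
Then $\hat v=-Dw$ on $\{\mu>0\}$, and
\be\label{qdef}
t^{2-2\alpha}P[u]=P_*+q,\qquad q=-w_\tau-bw+\tfrac12|Dw|^2 .
\ee
Adding a constant to $u$ amounts to adding a multiple of $e^{-b\tau}$ to $w$, which changes neither $q$ nor $Dw$.

\begin{proof}[Proof of Theorem \ref{thm:main} for \eqref{mfg}--\eqref{pp}]
Let $\vep_*>0$ be small, and let $e^\tau\in I$. By Proposition \ref{prop:paths}, there is $\ell=\ell(\Lambda)\ge3R_*$ such that $\mu(\cdot,s)$ is supported in $B_{\ell/2}$ for $|s-\tau|<3$. We rescale the time $e^\tau$ to $1$ by \eqref{scaling}. We then apply Proposition \ref{prop:flat}, followed by Theorem \ref{thm:flat} with $U=\cU$.

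If $K=K(\vep_*,\Lambda)$ is large, we obtain a smooth function $\tilde w$ on $B_\ell\times(\tau-\frac52,\tau+\frac52)$ such that
\be\label{small}
\|\tilde w\|_{C^5}\le\vep_*,\qquad\pi=(P_*+\tilde q)_+,\qquad\hat v=-D\tilde w\ \text{ on }\{\pi>0\},
\ee
where $\tilde q$ is associated with $\tilde w$ by \eqref{qdef}. For small $\vep_*$, we have $D^2(P_*+\tilde q)\le-\frac\lambda2\,\mathrm{Id}$. The zero set of $P_*+\tilde q$ is then a smooth radial graph close to $\partial B_{R_*}$, on which the spatial gradient does not vanish. This proves the statements about $m$.

Finally, $\nabla u$ is determined by $(m,v)$ on the connected open set $\{m>0\}$. Hence $w$ differs from $\tilde w$ there by a multiple of $e^{-bs}$, and $u$ is smooth up to the free boundary.
\end{proof}

\subsection{Exact rates of convergence}

Near $w=0$, the equation is governed by the operator
\[
\cL=-\theta P_*\Delta-DP_*\cdot D=-\theta P_*^{1-1/\theta}\dv\big(P_*^{1/\theta}D\,\cdot\,\big).
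\]
The same operator appears in the linearization of the porous medium equation at the Barenblatt profile, and its spectrum is known \cite{Seis}. We recall the part that we need.

The operator $\cL$ is symmetric on $C^2(\overline B_{R_*})$ for the scalar product of $\mathbb H=L^2(B_{R_*},P_*^{1/\theta-1}d\eta)$, and it preserves the polynomials of degree at most $n$. Hence $\mathbb H$ has an orthonormal basis of polynomial eigenfunctions. On the terms of highest degree, $\cL$ acts as $\lambda(\frac\theta2|\eta|^2\Delta+\eta\cdot D)$. Applying this to $|\eta|^{2j}$ times a homogeneous harmonic polynomial of degree $n-2j$, we find the eigenvalues
\[
\lambda\big(n+\theta j(2n-2j+d-2)\big),\qquad0\le2j\le n,
\]
where $n-2j\le1$ if $d=1$. The least of those with $n\ge2$ is the number $\nu$ in \eqref{sigma}. Therefore
\be\label{gap}
\langle\cL f,f\rangle_{\mathbb H}\ge\nu\|f\|_{\mathbb H}^2\quad\text{if }f\in C^2(\overline B_{R_*})\text{ is orthogonal to the affine functions.}
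\ee

\begin{proof}[Proof of Theorem \ref{thm:rate} for \eqref{mfg}--\eqref{pp}]
We may assume that $R>0$, since the case $R=0$ follows by letting $R\to0$. Let $J=[\tau_1,\tau_2]$ be the closure of $\log I$, so that \eqref{small} holds for every $\tau\in J$. The number $\vep_*$ will be fixed in Step 4, and the constants in Steps 1--3 do not depend on it. Define
\[
e(\tau)=\sup_{\Omega_\tau}\big(|Dw|+|q|\big)\ \text{ for }\tau\in[\tau_1-2,\tau_2+2],\qquad E(\tau)=\sup_{|s-\tau|\le2}e(s)\ \text{ for }\tau\in J .
\]
These functions are continuous and bounded by $C\vep_*$.

\textbf{Step 1.} We show that $E$ controls all derivatives. Fix $\tau\in J$ and consider $|s-\tau|\le2$. By \eqref{qdef}, $|w_s+bw|+|Dw|\le CE(\tau)$ on the convex sets $\Omega_s$, which contain the origin. Hence $|w-ce^{-bs}|\le CE(\tau)$ on these sets, for some constant $c$.

Since $P_*=-q$ on $\partial\Omega_s$, we also have $|h|\le CE(\tau)$. The extension in \eqref{small} has a bounded spatial gradient, so for this extension the bound on $w-ce^{-bs}$ persists on $\Omega_s\cup B_{R_*}$. We may thus apply part 2 of Lemma \ref{lem:cut}, and then Theorem \ref{thm:flat} with $\vep=CE(\tau)$. Using the implicit function theorem for $h$, we obtain
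\be\label{Ck}
|\nabla^k(w-ce^{-bs})|\le C_kE(\tau)\ \text{ in }\Omega_s,\qquad|\nabla^kh(\cdot,s)|\le C_kE(\tau),\qquad|s-\tau|\le1 .
\ee

\textbf{Step 2.} We linearize on a fixed ball. In $\Omega_\tau$, the equation $N[u]=0$ reads $\pi_\tau-D\pi\cdot Dw-\theta\pi\Delta w=0$. Since $\pi=P_*+q$, this is
\[
w_{\tau\tau}+bw_\tau-\cL w=Dw\cdot Dw_\tau-Dq\cdot Dw-\theta q\Delta w .
\]
Let $\chi$ be a smooth function that vanishes near $0$ and equals $1$ near $R_*$, and set
\[
\hat w(\eta,\tau)=w\Big(\eta+\chi(|\eta|)\,h\Big(\frac\eta{|\eta|},\tau\Big)\frac\eta{|\eta|},\ \tau\Big),\qquad|\eta|\le R_* .
\]
The change of variables maps $B_{R_*}$ onto $\Omega_\tau$. By \eqref{Ck}, it differs from the identity by $O(E)$ in every $C^k$ norm. It does not affect the term $ce^{-b\tau}$, which solves the linear equation. Therefore
\be\label{lineq}
|\hat w_{\tau\tau}+b\hat w_\tau-\cL\hat w|\le CE(\tau)^2\qquad\text{in }B_{R_*}\times J .
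\ee

Let $Y(\tau)$ be the norm of the component of $\hat w(\cdot,\tau)$ orthogonal in $\mathbb H$ to the affine functions. Then $Y\le CE$. By \eqref{gap} and \eqref{lineq},
\[
Y''+bY'-\nu Y\ge-CE^2\qquad\text{wherever }Y>0 .
\]
The roots of $\sigma^2+b\sigma-\nu$ are $\sigma_+$ and $-\sigma_-$. Set
\[
\cG(s)=\min\big(e^{-\sigma_-s},e^{\sigma_+s}\big),\qquad\Theta_a(\tau)=e^{-a\sigma_-(\tau-\tau_1)}+e^{-a\sigma_+(\tau_2-\tau)} .
\]
Since $\cG''+b\cG'-\nu\cG=-(\sigma_++\sigma_-)\delta_0$, the maximum principle gives
\be\label{Ybd}
Y(\tau)\le C\Theta_1(\tau)+C\int_J\cG(\tau-s)E(s)^2\,ds,\qquad\tau\in J .
\ee

\textbf{Step 3.} The affine modes are controlled by the conservation laws. Let $|s-\tau|\le1$. Since $\bar x\equiv0$, we have $\int\mu\,Dw=0$. Also
\[
\|\mu(s)-M\|_{L^1}\le\int\big(\beta(P_*+CE(\tau))-\beta(P_*-CE(\tau))\big)\le CE(\tau).
\]
Using \eqref{Ck} and integrating by parts, we deduce that
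\[
\frac\lambda\theta\,\langle\hat w(\cdot,s),\eta_i\rangle_{\mathbb H}=\int M\,\partial_i\hat w=O(E(\tau)^2).
\]
Hence, if $\bar w(s)$ denotes the projection of $\hat w(\cdot,s)$ onto the constants,
\be\label{L2}
\|\hat w(\cdot,s)-\bar w(s)\|_{\mathbb H}\le Y(s)+CE(\tau)^2 .
\ee

Next, $q(\cdot,\tau)$ vanishes somewhere in $\overline\Omega_\tau$. Otherwise it would have a strict sign there, so that $\mu(\tau)$ and $M$ would be ordered and distinct, although they have the same mass. Since $Dq=-Dw_\tau-bDw+D^2w\,Dw$, it follows that
\[
e(\tau)\le C\|\hat w-\bar w\|_{C^2(B_{R_*}\times[\tau-1,\tau+1])} .
\]
By compactness, for every $\delta>0$ the right-hand side is at most
\[
\delta\|\hat w-\bar w\|_{C^3(B_{R_*}\times[\tau-1,\tau+1])}+C_\delta\sup_{|s-\tau|\le1}\|\hat w(\cdot,s)-\bar w(s)\|_{\mathbb H}.
\]
Combining this with \eqref{Ck}, \eqref{Ybd}, and \eqref{L2}, we obtain, for $\tau\in[\tau_1+1,\tau_2-1]$,
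\be\label{closed}
e(\tau)\le(C\delta+C_\delta\vep_*)E(\tau)+C_\delta\Theta_1(\tau)+C_\delta\int_J\cG(\tau-s)E(s)^2\,ds .
\ee
For the remaining $\tau\in[\tau_1-2,\tau_2+2]$, we trivially have $e\le C\Theta_1$.

\textbf{Step 4.} Let $S_a=\sup e/\Theta_a$, which is finite. For $a\in\{\frac34,1\}$ we have $E\le CS_a\Theta_a$. Direct integration gives, for $\tau\in J$,
\[
\int_J\cG(\tau-s)\Theta_{3/4}(s)\,ds\le C\Theta_{3/4}(\tau),\qquad\int_J\cG(\tau-s)\Theta_{3/2}(s)\,ds\le C\Theta_1(\tau).
\]
Using $E^2\le C\vep_*E$ in \eqref{closed}, we find $S_{3/4}\le(C\delta+C_\delta\vep_*)S_{3/4}+C_\delta$. We fix $\delta$, and then $\vep_*$, small enough to conclude that $S_{3/4}\le C$. Then $E^2\le C\Theta_{3/2}$, and a second use of \eqref{closed} gives $S_1\le\frac12S_1+C$. Thus $E\le C\Theta_1$, and \eqref{rate} follows from \eqref{Ck}.

\textbf{Step 5.} We show that the exponents are optimal. Consider densities with ellipsoidal support,
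\[
m(x,t)=\frac1{a_1\cdots a_d}M\Big(\frac{x_1}{a_1},\dots,\frac{x_d}{a_d}\Big),\qquad u(x,t)=z(t)-\sum_i\frac{\dot a_i}{2a_i}x_i^2 .
\]
For a suitable $z$, this is a local solution provided that $\ddot a_i=-\lambda a_i^{-1}(a_1\cdots a_d)^{-\theta}$. It is then minimizing, by Lemma \ref{lem:calib}. With $a_i=t^\alpha r_i(\tau)$, the equations become
\[
r_i''+br_i'=\lambda\big(r_i-r_i^{-1}(r_1\cdots r_d)^{-\theta}\big),
\]
and $\sup|h|=R_*\max_i|r_i-1|$. The linearization at $r=(1,\dots,1)$ is $s_i''+bs_i'=\lambda(2s_i+\theta\sum_js_j)$. This equilibrium is hyperbolic, and its weakest stable and unstable exponents are $-\sigma_-$ and $\sigma_+$. Hence there is an orbit with $\sup|h|\asymp e^{-\sigma_-\tau}$ as $\tau\to\infty$, and another with $\sup|h|\asymp e^{\sigma_+\tau}$ as $\tau\to-\infty$ \cite[Ch.~X]{Hartman}.

The second orbit gives a solution with $m_0=\delta_0$ and $R=0$, which shows that $\sigma_+$ is optimal. The first, after a translation in $t$, gives a solution on $[0,T]$ for every large $T$, with fixed $R$ and $\Lambda$. The translation changes $h$ by $O(1/t)$. This is negligible if $d\ge2$, because then $\sigma_-<1$. If $d=1$, then $\sigma_-=1$, and this rate is attained by $\cM(\cdot,t+1)$.
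\end{proof}

\section{The terminal cost problem}\label{sec:tc}

A solution to \eqref{mfg}--\eqref{tc} solves the planning problem with its own terminal density. It therefore only remains to verify the second condition in \eqref{data}.

\begin{prop}\label{prop:tc}
Let $(m,v)$ be a curve on $[0,T]$ with the minimality property required for \eqref{tc} in Definition \ref{def:sol}. Then $\supp m(T)$ lies within a distance $CT^\alpha$ of $\supp m_0$, where $C=C(d,\theta,\kappa)$.
\end{prop}
\begin{proof}
The curve is minimizing, so \eqref{linfty} and \eqref{drift} hold. We first extend the density bound up to the terminal time. Since $m(T)$ is now free, in the proof of Lemma \ref{lem:displ} we may take a nondecreasing $\zeta$ that vanishes near $0$ and is constant near $T$. By \eqref{dissip}, the perturbation does not increase the terminal cost. Hence $\iint\ddot\zeta\,m^q\ge0$ for all $q\ge1+\theta$.

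As $\dot\zeta$ is an arbitrary nonnegative test function, $\int m^q$ agrees a.e.\ with a nonincreasing function of time. Letting $q\to\infty$, and using \eqref{linfty} and lower semicontinuity, we obtain
\[
\|m^\theta(t)\|_\infty\le CT^{2\alpha-2},\qquad T/4\le t\le T .
\]
Consequently, \eqref{firstvar} holds on $[T/4,T]$ for bounded competitors with a free endpoint, once we add $\kappa T\int p(T)m(T)$ to its left-hand side and $\kappa T\int p(T)m'(T)$ to its right-hand side. Given a Borel set $E$ of paths, take the competitor in which the paths of $E$ stop at time $T/4$. It has a bounded density, so
\[
\int_E\int_{T/4}^T\frac12|\dot\gamma|^2\,dt\,d\Q\le C(1+\kappa)\,T^{2\alpha-1}\,\Q(E).
\]
Since $E$ is arbitrary, the mean velocity $V=V_{T/4,3T/4}$ satisfies $|V|\le CT^{\alpha-1}$ for almost every path. By \eqref{drift} and its counterpart near $T$, we conclude that $|\gamma(T)-\gamma(0)|\le CT^\alpha$.
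\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rate} for \eqref{mfg}--\eqref{tc}]
We may assume that $R\le T^\alpha$, since otherwise $I$ is empty. By Proposition \ref{prop:tc}, condition \eqref{data} holds with $m_T=m(T)$ and $\Lambda=\Lambda(d,\theta,\kappa)$. The results of Section \ref{sec:main} therefore apply.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} L. Ambrosio, A. Figalli, {\it Geodesics in the space of measure-preserving maps and plans}, Arch. Ration. Mech. Anal. 194 (2009), 421--462.

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, {\it Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{BCS} L. Brasco, G. Carlier, F. Santambrogio, {\it Congested traffic dynamics, weak flows and very degenerate elliptic equations}, J. Math. Pures Appl. 93 (2010), 652--671.

\bibitem{CVW} L. A. Caffarelli, J. L. V\'azquez, N. I. Wolanski, {\it Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation}, Indiana Univ. Math. J. 36 (1987), 373--401.

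\bibitem{Carda} P. Cardaliaguet, {\it Weak solutions for first order mean field games with local coupling}, in Analysis and Geometry in Control Theory and its Applications, Springer, 2015, 111--158.

\bibitem{CG} P. Cardaliaguet, P. J. Graber, {\it Mean field games systems of first order}, ESAIM Control Optim. Calc. Var. 21 (2015), 690--722.

\bibitem{CMP} P. Cardaliaguet, S. Munoz, A. Porretta, {\it Free boundary regularity and support propagation in mean field games and optimal transport}, arXiv:2308.00314, 2023.

\bibitem{CMP2} P. Cardaliaguet, S. Munoz, A. Porretta, {\it Transporting a Dirac mass in a mean field planning problem}, arXiv:2506.16041, 2025.

\bibitem{CPT} P. Cardaliaguet, A. Porretta, D. Tonon, {\it Sobolev regularity for the first order Hamilton--Jacobi equation}, Calc. Var. Partial Differential Equations 54 (2015), 3037--3065.

\bibitem{CoFi} M. Colombo, A. Figalli, {\it Regularity results for very degenerate elliptic equations}, J. Math. Pures Appl. 101 (2014), 94--117.

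\bibitem{DaSa} S. Daneri, G. Savar\'e, {\it Eulerian calculus for the displacement convexity in the Wasserstein distance}, SIAM J. Math. Anal. 40 (2008), 1104--1122.

\bibitem{DeS} D. De Silva, {\it Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011), 223--238.

\bibitem{DSS} D. De Silva, O. Savin, {\it A note on higher regularity boundary Harnack inequality}, Discrete Contin. Dyn. Syst. 35 (2015), 6155--6163.

\bibitem{GoSe} D. Gomes, T. Seneci, {\it Displacement convexity for first-order mean-field games}, Minimax Theory Appl. 3 (2018), 261--284.

\bibitem{GMST} P. J. Graber, A. R. M\'esz\'aros, F. J. Silva, D. Tonon, {\it The planning problem in mean field games as regularized mass transport}, Calc. Var. Partial Differential Equations 58 (2019), no. 115.

\bibitem{Hartman} P. Hartman, {\it Ordinary Differential Equations}, Wiley, 1964.

\bibitem{KKV} C. Kienzler, H. Koch, J. L. V\'azquez, {\it Flatness implies smoothness for solutions of the porous medium equation}, Calc. Var. Partial Differential Equations 57 (2018), no. 18.

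\bibitem{Koch} H. Koch, {\it Non-Euclidean singular integrals and the porous medium equation}, Habilitation thesis, Universit\"at Heidelberg, 1999.

\bibitem{LL} J.-M. Lasry, P.-L. Lions, {\it Mean field games}, Jpn. J. Math. 2 (2007), 229--260.

\bibitem{LaSa} H. Lavenant, F. Santambrogio, {\it Optimal density evolution with congestion: $L^\infty$ bounds via flow interchange techniques and applications to variational mean field games}, Comm. Partial Differential Equations 43 (2018), 1761--1802.

\bibitem{LeeV} K.-A. Lee, J. L. V\'azquez, {\it Geometrical properties of solutions of the porous medium equation for large times}, Indiana Univ. Math. J. 52 (2003), 991--1016.

\bibitem{Lions} P.-L. Lions, {\it Cours au Coll\`ege de France}, 2009--2010.

\bibitem{Lisini} S. Lisini, {\it Characterization of absolutely continuous curves in Wasserstein spaces}, Calc. Var. Partial Differential Equations 28 (2007), 85--120.

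\bibitem{McCann} R. J. McCann, {\it A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{MM} N. Mimikos-Stamatopoulos, S. Munoz, {\it Regularity and long time behavior of one-dimensional first-order mean field games and the planning problem}, SIAM J. Math. Anal. 56 (2024), 43--78.

\bibitem{MTV} L. Monsaingeon, L. Tamanini, D. Vorotnikov, {\it The dynamical Schr\"odinger problem in abstract metric spaces}, arXiv:2012.12005, 2020.

\bibitem{Mu1} S. Munoz, {\it Classical and weak solutions to local first-order mean field games through elliptic regularity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 39 (2022), 1--39.

\bibitem{Mu2} S. Munoz, {\it Self-similar intermediate asymptotics for first-order mean field games}, arXiv:2404.02623, 2024.

\bibitem{Mu3} S. Munoz, {\it Optimal regularity at the free boundary in one-dimensional first-order mean field games}, arXiv:2605.06871, 2026.

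\bibitem{OPS} C. Orrieri, A. Porretta, G. Savar\'e, {\it A variational approach to the mean field planning problem}, J. Funct. Anal. 277 (2019), 1868--1957.

\bibitem{Porretta} A. Porretta, {\it Regularizing effects of the entropy functional in optimal transport and planning problems}, J. Funct. Anal. 284 (2023), no. 3.

\bibitem{Savin} O. Savin, {\it Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Seis} C. Seis, {\it Long-time asymptotics for the porous medium equation: the spectrum of the linearized operator}, J. Differential Equations 256 (2014), 1191--1223.

\bibitem{Stein} E. M. Stein, {\it Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Vazquez} J. L. V\'azquez, {\it The Porous Medium Equation. Mathematical Theory}, Oxford University Press, 2007.

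\bibitem{Villani} C. Villani, {\it Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}
\end{document}
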